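\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\surj}{\twoheadrightarrow}

\begin{document}

\title{Pure virtual braids, finite models, and residual nilpotence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suciu and Wang proved that the pure virtual braid group $vP_n$ and its
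upper-triangular subgroup are not $1$-formal when $n\ge 4$. We show that, in
this range, no finite-index subgroup of either group is filtered-formal, or
even admits a $1$-finite $1$-model. In particular, these groups are not
commensurable with quasi-projective groups. We also prove that $vP_n$ embeds in
its Malcev completion for every $n$. This answers a question of Bardakov and
Bellingeri, and implies that the virtual braid groups are residually finite.
Along the way, we show that the Chen ranks of both families agree with those of
their holonomy Lie algebras.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Background}

The virtual braid groups $vB_n$ arise in Kauffman's theory of virtual knots
\cite{Kauffman}. The \emph{pure virtual braid group} $vP_n$ consists of the
virtual braids that induce the trivial permutation. It is generated by elements
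$x_{ij}$ with $i\ne j$, and those with $i<j$ generate the \emph{upper pure
virtual braid group} $vP_n^+$. Bartholdi, Enriquez, Etingof, and Rains
\cite{BEER} came upon the same two families through the Yang--Baxter equation.
By their work and that of Lee \cite{Lee}, the associated graded Lie algebras of
these groups are quadratic.

The Malcev completions are harder to understand. The classical pure braid group
embeds in its Malcev completion, and its Malcev Lie algebra is quadratic, that
is, the group is $1$-formal. For $n\le 3$, the groups $vP_n$ and $vP_n^+$ have
both properties \cite{BMVW,SW}. For $n\ge 4$, the main theorem of Suciu and Wang
\cite{SW} says that they are not $1$-formal. This had been announced in
\cite{BEER}, on the basis of a Magma computation modulo terms of degree $5$. The
proof in \cite{SW} applies the Tangent Cone Theorem of \cite{DPS} to the
resonance variety of $vP_4^+$, computed with Macaulay2.

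\subsection{Formality and finite models}

A group that is not $1$-formal may still be governed by a finite amount of
infinitesimal data. It is said to have a \emph{$1$-finite $1$-model} if
Sullivan's algebra of forms on its classifying space has the same $1$-type as a
connected commutative differential graded algebra $A$ with $\dim A^1<\infty$.
For a finitely generated group, this happens if and only if the Malcev Lie
algebra is the lower central series completion of some finitely presented Lie
algebra \cite[Theorem 1.5]{PS19}; the relations need be neither quadratic nor
homogeneous. Examples include all $1$-formal groups and all fundamental groups
of smooth quasi-projective varieties, such as the non-$1$-formal pure braid
groups of the torus.

Our first main result, proved in \S\ref{sec:formal}, rules out every such
model, even after passing to a subgroup of finite index. We write $\Gamma_kK$
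for the lower central series of a group $K$, with $\Gamma_1K=K$. Recall that $K$
is \emph{filtered-formal} if its Malcev Lie algebra is isomorphic to the
completion of its associated graded Lie algebra \cite{SW19}.

\begin{theorem}
\label{thm:formal}
Let $G$ be $vP_n$ or $vP_n^+$, with $n\ge 4$. Let $K$ be a finite-index subgroup
of $G$ or, more generally, a finitely generated subgroup of $G$ that contains a
finite-index subgroup of $vP_4^+$.
\begin{enumerate}
\item\label{f1} The group $K$ has no $1$-finite $1$-model.
\item\label{f2} If $N$ is a normal subgroup of $K$ contained in
$K''\,\Gamma_5K$, then $K/N$ is not filtered-formal. In particular, none of $K$,
$K/K''$, and $K/\Gamma_5K$ is filtered-formal.
\item\label{f3} The index $5$ cannot be lowered: $G/\Gamma_4G$ is filtered-formal.
\end{enumerate}
\end{theorem}

Each of \eqref{f1} and \eqref{f2} contains the non-formality theorem of
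\cite{SW}, and neither proof uses a computer. The case of \eqref{f2} with $K=G$
and $N=\Gamma_5G$ corresponds to the computation reported in \cite{BEER}.
Part \eqref{f1} has the following geometric consequence.

\begin{corollary}
\label{cor:qp}
For $n\ge 4$, none of the groups $vB_n$, $vP_n$, and $vP_n^+$ is commensurable
with the fundamental group of a smooth complex quasi-projective variety, or of a
compact K\"ahler manifold.
\end{corollary}

\subsection{Residual nilpotence}

Theorem \ref{thm:formal} does not say how much of the group survives in the
Malcev completion. A finitely generated group embeds in this completion exactly
when it is residually torsion-free nilpotent. Whether $vP_n$ and $vP_n^+$ have
this property is a question of Bardakov and Bellingeri \cite{BB}, recorded in
\cite[\S 2.3]{SW}. Bardakov, Mikhailov, Vershinin, and Wu \cite{BMVW} settled
the case $n=3$, and \cite{SW} gives a second proof. To our knowledge, no case
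with $n\ge 4$ was known. Our second main result, proved in
\S\S\ref{sec:ou}--\ref{sec:rtfn}, covers all $n$.

\begin{theorem}
\label{thm:rtfn}
For every $n$, each non-trivial element of $vP_n$ has non-trivial image in some
group of unitriangular integer matrices. In particular, $vP_n$ and $vP_n^+$ are
residually torsion-free nilpotent.
\end{theorem}

\begin{corollary}
\label{cor:residual}
For every $n$, the group $vP_n$ is bi-orderable and residually a finite
$p$-group for every prime $p$, and the group $vB_n$ is residually finite.
Moreover, finite-type invariants in the sense of Goussarov, Polyak, and Viro
\cite{GPV} separate pure virtual braids.
\end{corollary}

The proof relies on a theorem of Chterental \cite{Chterental}, in the form given
by Bar-Natan, Dancso, and van der Veen \cite{BDV}: a pure virtual braid is
determined by its over-then-under diagram. The relationship between such
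diagrams and Hopf algebras is already discussed in \cite{BDV}. A related
construction appears in \cite[\S 5]{BEER}, where a prounipotent representation
of $vP_n$ is built from a universal $R$-matrix and shown to be faithful on
classical pure braids. Our contribution is to find Hopf algebras for which the
resulting representations are unipotent and also detect every diagram that does
not cancel completely. These Hopf algebras were used by Grinberg
\cite[Theorem 1.36]{Grinberg} to prove that certain natural operations on
connected graded Hopf algebras are linearly independent. Our detection argument
owes its general shape to that proof, and to Magnus' classical argument for
free groups.

\subsection{Chen ranks and Alexander invariants}

The Chen ranks $\theta_k(G)$ of a finitely generated group are the lower central
series ranks of $G/G''$. They are bounded above by the Chen ranks of the
holonomy Lie algebra $\fh(G)$, with equality when $G$ is $1$-formal. Suciu and
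Wang \cite[\S 9.4]{SW} verified equality for $vP_n^+$ with $n\le 6$ and for
$vP_n$ with $n\le 3$, and asked whether it holds in general. The change of
coordinates behind Theorem \ref{thm:formal} shows that it does.

\begin{theorem}
\label{thm:chen}
If $G$ is $vP_n$ or $vP_n^+$, then $\theta_k(G)=\theta_k(\fh(G))$ for all $n$
and $k$.
\end{theorem}

\section{Pure virtual braid groups and the Cayley transform}
\label{sec:cayley}

In this section we rewrite the Alexander matrices of our groups in coordinates
that make them linear. All Lie algebras are taken over $\C$.

\subsection{Presentations}
\label{subsec:pres}

By \cite{Bardakov}, the defining relations among the generators $x_{ij}$ of
$vP_n$ are
\begin{equation}
\label{eq:pres}
x_{ij}x_{ik}x_{jk}=x_{jk}x_{ik}x_{ij},\qquad x_{ij}x_{kl}=x_{kl}x_{ij},
\end{equation}
where different letters denote different indices. The group $vP_n^+$ is
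presented by the $x_{ij}$ with $i<j$ and those relations that involve only these
generators. There is a retraction $vP_n\to vP_n^+$ that sends $x_{ji}$ to
$x_{ij}^{-1}$ for $i<j$; see \cite[\S 2.3]{BEER}. For $n\ge 4$, killing the
generators that have an index greater than $4$ gives a further retraction onto
\[
Q:=vP_4^+ .
\]

More generally, by a \emph{Yang--Baxter presentation} we mean a finite
presentation with generators $x_e$, $e\in E$, in which each relation has the
form $x_ax_b=x_bx_a$ or $x_ax_bx_c=x_cx_bx_a$.

\subsection{Alexander invariants}

Let $G$ be a group with a Yang--Baxter presentation, and let $m$ be the number
of relations. The group algebra of $G/G'$ is $\Lambda=\C[t_e^{\pm1}]$, and the
universal abelian cover of the presentation complex has chain complex
\begin{equation}
\label{eq:alex}
\Lambda^m\xrightarrow{\ \partial_2\ }\Lambda^E\xrightarrow{\ \partial_1\ }\Lambda .
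\end{equation}
Here $\partial_1$ sends the basis vector $z_e$ to $t_e-1$. By Fox calculus,
$\partial_2$ sends the two kinds of relations to
\begin{equation}
\label{eq:fox}
\begin{gathered}
(t_a-1)z_b-(t_b-1)z_a,\\
(1-t_bt_c)z_a+(t_a-t_c)z_b+(t_at_b-1)z_c .
\end{gathered}
\end{equation}
Equivalently, elements $z_e$ of a $\Lambda$-module are the values $z(x_e)$ of a
$1$-cocycle on $G$ if and only if the expressions \eqref{eq:fox} vanish. The
middle homology of \eqref{eq:alex} is the Alexander invariant
$B(G)=(G'/G'')\otimes\C$.

The holonomy Lie algebra $\fh(G)$ has generators $r_e$ and relators $[r_a,r_b]$
and $[r_a,r_b]+[r_a,r_c]+[r_b,r_c]$. Over the polynomial ring $\C[\xi]$ in
variables $\xi_e$, consider the complex
\begin{equation}
\label{eq:lin}
\C[\xi]^m\longrightarrow\C[\xi]^E\longrightarrow\C[\xi]
\end{equation}
in which the basis vector $\eta_e$ goes to $\xi_e$ and the relations go to
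\begin{equation}
\label{eq:linfox}
\begin{gathered}
\xi_a\eta_b-\xi_b\eta_a,\\
-(\xi_b+\xi_c)\eta_a+(\xi_a-\xi_c)\eta_b+(\xi_a+\xi_b)\eta_c .
\end{gathered}
\end{equation}
These are the images of the relators of $\fh(G)$ under the Koszul differential.
By the presentation given in \cite[\S 6]{PS04} and the exactness of the Koszul
complex, the middle homology of \eqref{eq:lin} is the infinitesimal Alexander
invariant $\fB(\fh(G))=\fh(G)'/\fh(G)''$. This graded module is generated in its
lowest degree, which we call degree $0$.

The \emph{characteristic varieties} of a finitely generated group $K$ are the
Zariski closed sets
\[
\cV^1_d(K)=\{t\in\Hom(K,\C^*)\mid \dim H^1(K,\C_t)\ge d\}.
\]
Thus $\cV^1_d(G)$ is the set of points at which the specialization of
\eqref{eq:alex} has middle homology of dimension at least $d$. The
\emph{resonance variety} $\cR^1_d(G)$ is the corresponding set for
\eqref{eq:lin}.

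\begin{prop}
\label{prop:cayley}
Let $G$ be a group with a Yang--Baxter presentation. The Cayley transform
$\xi_e=(t_e-1)/(t_e+1)$ identifies
\[
\cV^1_d(G)\cap\{\text{all } t_e\ne-1\}\quad\text{with}\quad
\cR^1_d(G)\cap\{\text{all } \xi_e\ne\pm1\}.
\]
Moreover, the natural surjection $\fB(\fh(G))\surj\gr(B(G))$ of
\cite[Theorem 1.3]{SW} is an isomorphism, and $\theta_k(G)=\theta_k(\fh(G))$ for
all $k$.
\end{prop}

\begin{proof}
The Cayley transform is a ring isomorphism between $\Lambda$ with all $1+t_e$
inverted and $\C[\xi]$ with all $1-\xi_e^2$ inverted. Over this ring, set
$\eta_e=z_e/(1+t_e)$, so that $\partial_1\eta_e=\xi_e$. The identities
\[
\xi_a+\xi_b=\frac{2(t_at_b-1)}{(1+t_a)(1+t_b)},\qquad
\xi_a-\xi_c=\frac{2(t_a-t_c)}{(1+t_a)(1+t_c)}
\]
show that the expressions \eqref{eq:fox} are the expressions \eqref{eq:linfox}
multiplied by the units $(1+t_a)(1+t_b)$ and $\frac12(1+t_a)(1+t_b)(1+t_c)$,
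respectively. Hence the localized complexes \eqref{eq:alex} and \eqref{eq:lin}
are isomorphic, which gives the first claim.

It also follows that the localizations of $B(G)$ and $\fB(\fh(G))$ are
isomorphic. The augmentation ideal $I\subset\Lambda$ corresponds to the ideal
generated by the $\xi_e$, and the inverted elements lie outside these maximal
ideals. Therefore $\dim I^kB(G)/I^{k+1}B(G)=\dim\fB(\fh(G))_k$ for all $k\ge0$,
and the surjection is an isomorphism. The left side equals $\theta_{k+2}(G)$ by
Massey's formula \cite{Massey}, and the right side equals
$\theta_{k+2}(\fh(G))$. Finally, both first Chen ranks equal $|E|$.
\end{proof}

Theorem \ref{thm:chen} is a special case of this proposition.

\subsection{The first characteristic variety of $vP_4^+$}

We now pass to the reciprocal coordinates. Suppose that the $t_e$ and $z_e$ lie
in a field containing $\C$, with $t_e\ne0,1$, and put
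\[
u_e=\frac{t_e+1}{t_e-1},\qquad p_e=\frac{z_e}{t_e-1}.
\]
By the same kind of calculation, the expressions \eqref{eq:fox} become
\begin{equation}
\label{eq:ufox}
\begin{gathered}
(t_a-1)(t_b-1)\,(p_b-p_a),\\
\tfrac12(t_a-1)(t_b-1)(t_c-1)\,
\bigl(u_a(p_c-p_b)+u_b(p_c-p_a)+u_c(p_b-p_a)\bigr).
\end{gathered}
\end{equation}
For the group $Q$, the three commutation relations say that $p_{12}=p_{34}$,
$p_{13}=p_{24}$, and $p_{14}=p_{23}$. Assume this, and set
$\alpha=p_{14}-p_{13}$ and $\gamma=p_{13}-p_{12}$. For the triples $123$, $124$,
and $134$, the last factors in the second line of \eqref{eq:ufox} are then the
entries of $M(u)\binom{\alpha}{\gamma}$, where
\begin{equation}
\label{eq:M}
M(u)=\begin{pmatrix}
u_{12}+u_{13}& u_{13}+u_{23}\\
u_{24}-u_{12}& u_{14}+u_{24}\\
u_{34}-u_{13}& -u_{13}-u_{14}
\end{pmatrix}.
\end{equation}
The triple $234$ gives $-(u_{24}+u_{34})\alpha-(u_{23}+u_{24})\gamma$, which is
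minus the sum of the other three. We will make repeated use of the point
\begin{equation}
\label{eq:v}
v=(v_{12},v_{13},v_{14},v_{23},v_{24},v_{34})=(1,1,3,-3,-1,5).
\end{equation}
The rows of $M(v)$ are $(2,-2)$, $(-2,2)$, $(4,-4)$, so $M(v)\binom11=0$.

Let $T=\Hom(Q,\C^*)=(\C^*)^6$, and let $T^\circ\subset T$ be the open set on
which all $t_e\ne1$.

\begin{lemma}
\label{lem:W}
The Zariski closure $W$ of $\cV^1_1(Q)\cap T^\circ$ in $T$ is irreducible. It
contains the identity, and it is singular at $(-1,\dots,-1)$.
\end{lemma}

\begin{proof}
For $t\in T^\circ$, a cocycle is a coboundary precisely when all the $p_e$ are
equal. Hence $H^1(Q,\C_t)\cong\ker M(u)$. The map $t\mapsto u$ is an isomorphism
from $T^\circ$ onto $\{u\in\C^6\mid \text{all } u_e\ne\pm1\}$. It therefore
identifies $\cV^1_1(Q)\cap T^\circ$ with a Zariski open neighborhood of $0$ in
$\Sigma=\{u\mid\rank M(u)\le1\}$.

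The six entries of $M(u)$ are linearly independent. Indeed, if they all vanish,
then $u_{12}=u_{23}=u_{24}=-u_{13}=-u_{14}=-u_{34}$, and $u_{13}+u_{14}=0$ forces
$u=0$. Thus $\Sigma$ is the variety of $3\times2$ matrices of rank at most $1$,
which is irreducible and singular at $0$. The point $u=0$ corresponds to
$t=(-1,\dots,-1)$. Finally, $sv\in\Sigma$ for all $s\in\C$, and the
corresponding characters tend to the identity as $s\to\infty$.
\end{proof}

\section{Finite models and filtered formality}
\label{sec:formal}

We now prove Theorem \ref{thm:formal}. The obstructions live in the twisted
cohomology of $Q$, and the transfer carries them to other groups.

\subsection{Transfer}

Let us say that a finitely generated group $K$ \emph{dominates} $Q$ if there are
a finite-index subgroup $Q_0\le Q$ and homomorphisms $\sigma\colon Q_0\to K$ and
$\pi\colon K\to Q$ such that $\pi\sigma$ is the inclusion. In this situation, for
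each $\C[Q]$-module $A$, the map $\pi^*\colon H^i(Q,A)\to H^i(K,A)$ has a left
inverse which is natural in $A$, namely
\begin{equation}
\label{eq:tau}
\tau=[Q:Q_0]^{-1}\operatorname{cor}_{Q_0}^{Q}\circ\,\sigma^* .
\end{equation}

\subsection{Finite models}

We use the following result of Budur and Wang, which builds on work of Dimca and
Papadima \cite{DP}. The formulation is that of \cite[Theorem 4.3]{PS19}.

\begin{theorem}[\cite{BW}]
\label{thm:bw}
If a finitely generated group $K$ has a $1$-finite $1$-model, then, for each
$d$, the irreducible components of $\cV^1_d(K)$ that contain the identity are
algebraic subtori of $\Hom(K,\C^*)$.
\end{theorem}

The image of $W$ may well lie in a subtorus contained in $\cV^1_1(K)$, so we
have to choose the depth $d$ according to $K$.

\begin{prop}
\label{prop:nomodel}
A group $K$ that dominates $Q$ has no $1$-finite $1$-model.
\end{prop}

\begin{proof}
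Choose a classifying space $X$ for $K$ with finite $1$-skeleton, and one for $Q$
with finite $2$-skeleton. Let $Y$ be the mapping cylinder of a cellular map
inducing $\pi$. The pair $(Y,X)$ has finitely many relative $2$-cells, and its
coboundary matrices have entries in $\Lambda$. Hence the function
$g(t)=\dim H^2(Y,X;\C_t)$ is finite and upper semicontinuous for the Zariski
topology on $T$. Since $\pi^*$ is injective on $H^1$ and $H^2$, the exact
sequence of the pair gives
\begin{equation}
\label{eq:sum}
\dim H^1(K,\C_{t\circ\pi})=\dim H^1(Q,\C_t)+g(t).
\end{equation}

Let $d-1$ be the minimum of $g$ on $W$. Write $\hat\pi(t)=t\circ\pi$, and put
$Z=\hat\pi^{-1}(\cV^1_d(K))$. By \eqref{eq:sum}, we have $W\subseteq Z$. The open
set $\Omega=\{t\in T^\circ\mid g(t)\le d-1\}$ meets $W$, because $W$ is
irreducible, and \eqref{eq:sum} shows that $Z\cap\Omega\subseteq W$. If $Z'$ is
closed and irreducible with $W\subseteq Z'\subseteq Z$, then $Z'\cap\Omega$ is
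dense in $Z'$, and so $Z'=W$. That is, $W$ is an irreducible component of $Z$.

Suppose that $K$ has a $1$-finite $1$-model. The set $\hat\pi(W)$ is irreducible
and contains the identity, so by Theorem \ref{thm:bw} it lies in a subtorus
$T'\subseteq\cV^1_d(K)$. The identity component of $\hat\pi^{-1}(T')$ is a
subtorus of $T$ lying between $W$ and $Z$, and hence it equals $W$. This is
impossible, since $W$ is singular by Lemma \ref{lem:W}.
\end{proof}

\subsection{Filtered formality}

With $v$ as in \eqref{eq:v}, set
\[
q_{12}=q_{34}=0,\qquad q_{13}=q_{24}=1,\qquad q_{14}=q_{23}=2,
\]
and define $\lambda,\mu\in\Hom(Q,\C)$ by $\lambda(x_e)=1/v_e$ and
$\mu(x_e)=q_e/v_e$. Let $A=\C[h]/(h^4)$, with $x\in Q$ acting as multiplication
by $\exp(h\lambda(x))$. The quotient $A/hA$ is the trivial module $\C$.

\begin{lemma}
\label{lem:nolift}
The class $\mu$ is not in the image of $H^1(Q,A)\to H^1(Q,\C)$.
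\end{lemma}

\begin{proof}
Suppose otherwise, and put $t_e=\exp(h/v_e)$. There are then $z_e\in\C[[h]]$ with
constant terms $q_e/v_e$ for which the expressions \eqref{eq:fox} vanish modulo
$h^4$. Work in the field $\C((h))$, and consider the power series $P_e=hp_e$ and
$w_e=hu_e/2$. They satisfy
\[
P_e\equiv q_e \pmod h,\qquad
w_e=\frac h2\coth\frac{h}{2v_e}\equiv v_e+\frac{h^2}{12v_e}\pmod{h^4}.
\]
Each $t_e-1$ is $h$ times a unit of $\C[[h]]$. So, up to units, the expressions
\eqref{eq:ufox} are
\[
h(P_b-P_a)\quad\text{and}\quad
h\bigl(w_a(P_c-P_b)+w_b(P_c-P_a)+w_c(P_b-P_a)\bigr).
\]
It follows that, modulo $h^3$, the matrix $M(w)$ annihilates the vector with
entries $P_{14}-P_{13}$ and $P_{13}-P_{12}$. These entries are units, so all
$2\times2$ minors of $M(w)$ vanish modulo $h^3$. But with $s=h^2/12$, the minor
on the first and third rows is congruent modulo $h^3$ to
\[
(2+2s)\bigl(-4-\tfrac43s\bigr)-\bigl(-2+\tfrac23s\bigr)\bigl(4-\tfrac45s\bigr)
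\equiv-\tfrac{224}{15}\,s,
\]
a contradiction.
\end{proof}

\begin{lemma}
\label{lem:straight}
Let $\fn=\bigoplus_{k\ge1}\fn_k$ be a finite-dimensional graded Lie algebra, and
let $\fn^\flat$ be the subalgebra generated by $\fn_1$. Let $L$ be a finitely
generated, filtered-formal group. Every homomorphism $\rho\colon L\to\exp(\fn)$
agrees, modulo $\exp(\fn_{\ge2})$, with a homomorphism
$\rho'\colon L\to\exp(\fn^\flat)$.
\end{lemma}

\begin{proof}
The map $\rho$ induces a filtered morphism from the Malcev Lie algebra $\fm(L)$
to $\fn$, and hence a graded morphism $\gr(L)\to\fn$. The image of the latter
lies in $\fn^\flat$, since $\gr(L)$ is generated in degree $1$. Choose a filtered
isomorphism $\fm(L)\to\widehat{\gr}(L)$. After composing with a graded
automorphism, we may assume that it induces the identity on $\gr(L)$. The
composite $\fm(L)\to\widehat{\gr}(L)\to\fn^\flat$ exponentiates to the required
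homomorphism.
\end{proof}

\begin{prop}
\label{prop:notff}
If $K$ dominates $Q$, and $N$ is a normal subgroup of $K$ contained in
$K''\,\Gamma_5K$, then $K/N$ is not filtered-formal.
\end{prop}

\begin{proof}
Let $\fn$ be the Lie algebra of matrices
$\left(\begin{smallmatrix}a&b\\0&0\end{smallmatrix}\right)$ with
$a,b\in h\C[h]/(h^5)$, graded by powers of $h$. The group $\exp(\fn)$ is
metabelian and nilpotent of class at most $4$. Every bracket has $a=0$, so all
elements of $\fn^\flat$ have $a\in\C h$.

This time, put $t_e=(2v_e+h)/(2v_e-h)$, so that $u_e=2v_e/h$. Since
$M(v)\binom11=0$, the expressions \eqref{eq:ufox} vanish for $p_e=q_e$. Hence
\[
\rho(x_e)=\begin{pmatrix}t_e&(t_e-1)q_e\\0&1\end{pmatrix}
\equiv\begin{pmatrix}1+h\lambda(x_e)&h\mu(x_e)\\0&1\end{pmatrix}\pmod{h^2}
\]
defines a homomorphism $\rho\colon Q\to\exp(\fn)$, and $\rho\pi$ factors through
$K/N$.

If $K/N$ were filtered-formal, Lemma \ref{lem:straight} would give a homomorphism
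on $K$ of the form
\[
x\longmapsto\begin{pmatrix}\exp(h\lambda(\pi x))&h\,z(x)\\0&1\end{pmatrix},
\qquad z(x)\in\C[h]/(h^4),
\]
with $z\equiv\mu\pi$ modulo $h$. Then $z$ is a cocycle on $K$ with values in $A$,
and its class reduces to $\pi^*\mu$. By the naturality of \eqref{eq:tau}, the
class $\tau[z]\in H^1(Q,A)$ reduces to $\mu$, contrary to Lemma \ref{lem:nolift}.
\end{proof}

\begin{lemma}
\label{lem:three}
If $G$ has a Yang--Baxter presentation, then $G/\Gamma_4G$ is filtered-formal.
\end{lemma}

\begin{proof}
The substitution $x_e\mapsto x_e^{-1}$ preserves the relations. It induces an
involution of $\fm=\fm(G/\Gamma_4G)$ which acts as $(-1)^k$ on $\gr_k(\fm)$. Let
$V_2$ be the $(+1)$-eigenspace, let $V_3=\Gamma_3\fm$, and let $V_1$ be a
complement to $V_3$ in the $(-1)$-eigenspace. Then $\fm=V_1\oplus V_2\oplus V_3$
and $\Gamma_2\fm=V_2\oplus V_3$. We have $[V_1,V_1]\subseteq V_2$ and
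$[V_1,V_2]\subseteq V_3$, and the remaining brackets lie in $\Gamma_4\fm=0$. Thus
$\fm\cong\gr(\fm)$.
\end{proof}

\subsection{Finite-index subgroups of $vP_n$ and $vP_n^+$}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
The group $K$ dominates $Q$: take $Q_0=K\cap Q$, let $\sigma$ be the inclusion,
and let $\pi$ be the restriction of the retraction $G\to Q$ from
\S\ref{subsec:pres}. The three claims now follow from Proposition
\ref{prop:nomodel}, Proposition \ref{prop:notff}, and Lemma \ref{lem:three}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qp}]
Both classes of manifolds are closed under finite covers, and $vP_n$ has finite
index in $vB_n$. If the claim failed, some finite-index subgroup of $vP_n$ or
$vP_n^+$ would be the fundamental group of such a manifold. It would then have a
$1$-finite $1$-model, by \cite{Morgan} or \cite{DGMS}, contrary to Theorem
\ref{thm:formal}.
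\end{proof}

\section{Over-then-under diagrams and Hopf algebras}
\label{sec:ou}

We turn to Theorem \ref{thm:rtfn}. In this section we attach a representation of
$vP_n$ to a Hopf algebra, and describe the action of a braid in terms of its
over-then-under diagram.

\subsection{Weighted diagrams}

A \emph{diagram} $D$ consists of a finite set $C$ of \emph{crossings}, a
\emph{weight} function $k\colon C\to\Z$, and two decompositions
\[
C=O_1\sqcup\dots\sqcup O_m=U_1\sqcup\dots\sqcup U_n
\]
into linearly ordered, possibly empty, sets. We call these the \emph{over-lists}
and the \emph{under-lists}. The \emph{sign} of a crossing $c$ is $(-1)^{k(c)}$.
When $m=n$, the lists and the signs form the Gauss diagram of a virtual tangle
whose $i$-th strand first passes over the crossings in $O_i$, and then under
those in $U_i$. These are the virtual OU diagrams of \cite{BDV}.

A \emph{bigon} is a pair of crossings of opposite signs which are adjacent in an
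over-list and also in an under-list. It is \emph{parallel} if the two lists order
it in the same way, and \emph{antiparallel} otherwise. If its weights are $2p$
and $2q+1$, in either order, we define its \emph{defect} to be
\begin{equation}
\label{eq:defect}
q-p\ \text{ if it is parallel},\qquad p-q-1\ \text{ if it is antiparallel}.
\end{equation}
Deleting a bigon, of any defect, is a Reidemeister~2 move on the underlying Gauss
diagram.

\subsection{The diagram of a braid word}

To each word $w$ in the letters $x_{ij}^{\pm1}$ we assign a diagram $D(w)$ with
$m=n$. The empty word gets the diagram with no crossings. Suppose that $D(w)$ is
defined, and that its $i$-th under-list is $(c_1,\dots,c_r)$. Put $l=0$ for the
letter $x_{ij}$ and $l=1$ for the letter $x_{ij}^{-1}$. The diagram
$D(wx_{ij}^{\pm1})$ is obtained by adding crossings $e$, $c_a'$, $c_a''$, for
$1\le a\le r$, according to the following rules.
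\begin{enumerate}
\item[(a)] In its over-list, $c_a$ is replaced by $(c_a',c_a,c_a'')$ if $k(c_a)$
is even, and by $(c_a'',c_a,c_a')$ if $k(c_a)$ is odd. Then $e$ is appended to
$O_i$.
\item[(b)] The list $(c_r'',\dots,c_1'',e,c_1',\dots,c_r')$ is appended to $U_j$
if $l=0$, and its reverse is appended if $l=1$.
\item[(c)] The new weights are $k(e)=l$, $k(c_a')=k(c_a)+l$, and
$k(c_a'')=k(c_a)+l-1$.
\end{enumerate}

If we remember only the signs, this is the bulk glide move of \cite{BDV}. Indeed,
after the letter is stacked onto $D(w)$, strand $i$ passes under
$c_1,\dots,c_r$ and then over strand $j$ at $e$. The glide slides $e$ backwards
along strand $i$, past $c_r,\dots,c_1$, and drags a finger of strand $j$ with it.
This finger passes under the upper strand of $c_a$ twice, at $c_a'$ to the left
of strand $i$ and at $c_a''$ to the right. The upper strand of $c_a$ runs from
left to right exactly when $c_a$ is positive, and strand $j$ runs from right to
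left exactly when $e$ is positive. This gives (a), (b), and the signs in (c).

The outcome of gliding does not depend on the order of the moves
\cite[Theorem 3.3 and \S 4]{BDV}, so the signed diagram underlying $D(w)$ is the
OU form of $w$. Chterental's theorem asserts that this OU form, reduced by
Reidemeister~1 and~2 moves, is a complete invariant of pure virtual braids. We
need only the following special case.

\begin{theorem}[{\cite{Chterental}, \cite[Theorem 4.1]{BDV}}]
\label{thm:cht}
If all the crossings of $D(w)$ can be removed by successively deleting bigons,
then $w$ represents the identity of $vP_n$.
\end{theorem}

\subsection{Operators attached to diagrams}

Let $H$ be a Hopf algebra over $\Z$, with coproduct $\Delta$, counit
$\varepsilon$, and bijective antipode $S$. We use Sweedler's notation
$\Delta(h)=h_{(1)}\otimes h_{(2)}$, with sums understood. A diagram $D$ defines a
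linear map $Z_D\colon H^{\otimes m}\to H^{\otimes n}$ by
\begin{equation}
\label{eq:Z}
Z_D(a_1\otimes\dots\otimes a_m)=\bigotimes_{j=1}^n\ \prod_{c\in U_j}S^{k(c)}(h_c).
\end{equation}
Here $\bigotimes_{c\in O_i}h_c$ is the iterated coproduct of $a_i$, read as
$\varepsilon(a_i)$ if $O_i$ is empty, and all products follow the order of the
lists. For the diagram with no crossings we get
$Z_\emptyset(a_1\otimes\dots\otimes a_m)=\varepsilon(a_1\cdots a_m)\,1^{\otimes n}$.

\begin{lemma}
\label{lem:cancel}
Deleting a bigon of defect zero does not change $Z_D$.
\end{lemma}

\begin{proof}
Let $c,d$ be the two crossings, in the order of their over-list. By
coassociativity, we may write $h_c\otimes h_d=h_{(1)}\otimes h_{(2)}$. Defect zero
means that the weights are $s$ and $s+1$, where $s$ is even in the parallel case
and odd in the antiparallel case. The map $S^s$ is multiplicative for even $s$
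and anti-multiplicative for odd $s$. In both cases, then, the bigon contributes
to \eqref{eq:Z} the factor
\[
S^s\bigl(S^{k(c)-s}(h_{(1)})\,S^{k(d)-s}(h_{(2)})\bigr)=\varepsilon(h)1 .
\]
The claim follows from the counit axiom.
\end{proof}

\subsection{Representations of $vP_n$}

Let $V=H\otimes H$. We make $V$ into a right $H$-module and a left $H$-comodule by
\[
(a\otimes g)\cdot h=a\otimes gh,\qquad
\delta(a\otimes g)=S^{-1}(g_{(3)})\,a_{(1)}\,g_{(1)}\otimes(a_{(2)}\otimes g_{(2)}).
\]
The map $\delta$ is coassociative because $S^{-1}$ reverses coproducts. Write
$\delta(v)=v_{(-1)}\otimes v_{(0)}$. Since $S^{-1}$ also reverses products, we have
\begin{equation}
\label{eq:yd}
\delta(v\cdot h)=S^{-1}(h_{(3)})\,v_{(-1)}\,h_{(1)}\otimes v_{(0)}\cdot h_{(2)} .
\end{equation}
Thus $V$ is a Yetter--Drinfeld module \cite{Yetter}. Define an automorphism $R$ of
$V\otimes V$ by
\begin{equation}
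\label{eq:R}
R(v\otimes v')=v_{(0)}\otimes v'\cdot v_{(-1)},\qquad
R^{-1}(v\otimes v')=v_{(0)}\otimes v'\cdot S(v_{(-1)}).
\end{equation}
Let $R_{ij}$ be the operator on $V^{\otimes n}$ given by $R$, with the $i$-th
factor in the role of $v$ and the $j$-th factor in the role of $v'$. As is well
known, these operators satisfy the Yang--Baxter equation. Indeed, by
\eqref{eq:yd} and the identity $h_{(2)}S^{-1}(h_{(1)})=\varepsilon(h)1$, both
$R_{12}R_{13}R_{23}$ and $R_{23}R_{13}R_{12}$ send $u\otimes v\otimes v'$ to
\[
u_{(0)}\otimes v_{(0)}\cdot u_{(-1)}\otimes v'\cdot v_{(-1)}u_{(-2)} .
\]
By \eqref{eq:pres}, we obtain a right action of $vP_n$ on $V^{\otimes n}$ in which
$x_{ij}$ acts as $R_{ij}$.

\begin{prop}
\label{prop:action}
If a word $w$ acts trivially on $V^{\otimes n}$, then $Z_{D(w)}=Z_\emptyset$.
\end{prop}

\begin{proof}
We claim that every word $w$ acts by
\begin{equation}
\label{eq:Phi}
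v_1\otimes\dots\otimes v_n\longmapsto
\bigotimes_{j=1}^n\Bigl((v_j)_{(0)}\cdot\prod_{c\in U_j}S^{k(c)}(h_c)\Bigr),
\end{equation}
where the lists and weights are those of $D(w)$, and
$\bigl(\bigotimes_{c\in O_i}h_c\bigr)\otimes(v_i)_{(0)}$ is the iterated coaction
of $v_i$.

This is clear for the empty word. Assume it for $w$, and apply $R_{ij}^{\pm1}$.
The $i$-th factor of \eqref{eq:Phi} is $(v_i)_{(0)}\cdot g$, with
$g=\prod_{a=1}^rS^{k(c_a)}(h_{c_a})$. Coacting once more on $(v_i)_{(0)}$ creates a
new tensor factor $h_e$ at the end of $O_i$. By \eqref{eq:yd} and \eqref{eq:R}, the
element $g$ in the $i$-th factor is replaced by $g_{(2)}$, while the $j$-th factor
is multiplied on the right by
\begin{equation}
\label{eq:new}
S^l\bigl(S^{-1}(g_{(3)})\,h_e\,g_{(1)}\bigr).
\end{equation}
Even powers of $S$ preserve coproducts and odd powers reverse them. Hence, with
the over-lists modified by rule (a),
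\[
g_{(1)}\otimes g_{(2)}\otimes g_{(3)}=
\prod_aS^{k(c_a)}(h_{c_a'})\otimes\prod_aS^{k(c_a)}(h_{c_a})\otimes
\prod_aS^{k(c_a)}(h_{c_a''}).
\]
Substituting this into \eqref{eq:new} gives the order in rule (b) and the weights
in rule (c). This proves the claim.

Now take $v_i=a_i\otimes1$, and apply $\varepsilon\otimes\id\colon V\to H$ to each
factor of \eqref{eq:Phi}. Since $\delta(a\otimes1)=a_{(1)}\otimes(a_{(2)}\otimes1)$,
the result is $Z_{D(w)}(a_1\otimes\dots\otimes a_n)$. If $w$ acts trivially, the
result is also $Z_\emptyset(a_1\otimes\dots\otimes a_n)$.
\end{proof}

\section{Unitriangular representations and residual nilpotence}
\label{sec:rtfn}

In this last section we apply the above construction to one family of Hopf
algebras, and complete the proof of Theorem \ref{thm:rtfn}.

\subsection{The Hopf algebras}

For $N\ge1$, let $H_N$ be the free associative ring on generators $y_{ab}$, with
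$0\le a<b\le N$. Put $y_{aa}=1$, and define
\[
\Delta(y_{ab})=\sum_{c=a}^by_{ac}\otimes y_{cb},\qquad \deg y_{ab}=b-a .
\]
This is a connected graded bialgebra, and thus a Hopf algebra with bijective
antipode; compare \cite{Grinberg}. The words in the generators form a $\Z$-basis,
and there are finitely many of each degree. The \emph{length} of a word is its
number of letters.

For $H=H_N$, the action of $vP_n$ on $V^{\otimes n}$ preserves the total degree.

\begin{prop}
\label{prop:unip}
For $H=H_N$, each homogeneous component of $V^{\otimes n}$ has a finite ordered
$\Z$-basis in which $vP_n$ acts by unitriangular matrices.
\end{prop}

\begin{proof}
Use the basis of tensors $\bigotimes_i(a_i\otimes g_i)$, where the $a_i$ and $g_i$
are words. Let $\ell$ be the total length of all $2n$ words, and let $\ell'$ be the
total length of the $a_i$. It is enough to show that $R_{ij}-\id$ takes each basis
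element to a combination of basis elements having either larger $\ell$, or the same
$\ell$ and smaller $\ell'$.

The words of length at least $r$ span the $r$-th power of $\ker\varepsilon$. The
product, the coproduct, and $S^{\pm1}$ respect the filtration by these powers. The
associated graded Hopf algebra $\bar H$ is the same free ring, with every generator
$y_{ab}$ primitive. In particular, $\bar H$ is cocommutative. Now $R$ sends
$(a\otimes g)\otimes(a'\otimes g')$ to
\[
(a_{(2)}\otimes g_{(2)})\otimes\bigl(a'\otimes g'\,S^{-1}(g_{(3)})\,a_{(1)}\,g_{(1)}\bigr).
\]
So $R$ does not decrease $\ell$, and its $\ell$-preserving part is given by the same
formula in $\bar H$. In $\bar H$, the coproduct of the word $a$ is $1\otimes a$ plus
terms whose second factor is shorter than $a$. The latter terms decrease $\ell'$.
The term $1\otimes a$ returns the original basis element, because cocommutativity
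gives $g_{(2)}\otimes S^{-1}(g_{(3)})g_{(1)}=g\otimes1$.
\end{proof}

\subsection{Doubling}

A \emph{block} of a diagram is a non-empty set of crossings which is an interval in
an over-list and also an interval in an under-list. Large blocks would complicate
the calculation below, so we first break them up.

Let $D$ be a diagram with $m$ over-lists. Its \emph{double} $\widetilde D$ has two
crossings $c^1,c^2$ of weight $k(c)$ for each crossing $c$ of $D$. It has $2m$
over-lists, namely two copies $O_i^1,O_i^2$ of each $O_i$. Its under-lists are
obtained from those of $D$ by replacing $c$ with $(c^1,c^2)$ if $k(c)$ is even, and
with $(c^2,c^1)$ if $k(c)$ is odd. Since $\Delta$ is multiplicative and $S$ is
anti-multiplicative,
\begin{equation}
\label{eq:double}
Z_{\widetilde D}(a_1\otimes b_1\otimes\dots\otimes a_m\otimes b_m)
=Z_D(a_1b_1\otimes\dots\otimes a_mb_m).
\end{equation}

\begin{lemma}
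\label{lem:blocks}
The maximal blocks of $\widetilde D$ partition its set of crossings. Each of them is
either a single crossing, or a bigon with the same defect as some bigon of $D$.
\end{lemma}

\begin{proof}
All crossings in a block have the same superscript, while no three consecutive
crossings in an under-list do. Hence blocks have at most two elements, and distinct
two-element blocks are disjoint. Suppose that $\{c^s,d^s\}$ is a block. Then $c$ and
$d$ are adjacent in an over-list and in an under-list of $D$. If their weights had
the same parity, the superscripts in $\widetilde D$ would read $1,2,1,2$ or
$2,1,2,1$, and $c^s,d^s$ would not be adjacent. So $\{c,d\}$ is a bigon, with the same
weights and relative orders as $\{c^s,d^s\}$.
\end{proof}

\subsection{Detecting diagrams}

\begin{prop}
\label{prop:detect}
Let $D$ be a diagram with $r\ge1$ crossings and no bigon of defect zero. Then
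$Z_D\ne Z_\emptyset$ for $H=H_{2r}$.
\end{prop}

\begin{proof}
Put $N=2r$. By \eqref{eq:double}, it suffices to find a homogeneous element of
positive degree on which $Z_{\widetilde D}$ is non-zero. From now on, all lists and
blocks are those of $\widetilde D$. Identify its set of crossings with
$C=\{1,\dots,N\}$, in such a way that each over-list is an interval of integers in
increasing order. For an interval $J=\{a+1,\dots,b\}$, write $y_J=y_{ab}$. In
particular, $y_\emptyset=1$, and we abbreviate $y_{\{c\}}$ to $y_c$.

Let $y$ be the tensor product of the elements $y_O$, as $O$ runs through the
over-lists. It has degree $N>0$. By the formula for $\Delta$,
\begin{equation}
\label{eq:states}
Z_{\widetilde D}(y)=\sum_f\ \bigotimes_{j=1}^n\ \prod_{c\in U_j}
S^{k(c)}\bigl(y_{f^{-1}(c)}\bigr),
\end{equation}
where $f$ runs through the maps $C\to C$ that restrict to a weakly increasing
self-map of each over-list. We compute the coefficient in \eqref{eq:states} of the
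basis element
\[
\omega=\bigotimes_{j=1}^n\ \prod_{c\in U_j}y_c .
\]

\emph{Step 1: only maps that preserve each maximal block contribute.}
Give $y_J$ the multidegree in $\Z^C$ equal to the indicator function of $J$. This is a
Hopf algebra grading, so $S^{\pm1}$ preserves it. Hence, if a word in $y_1,\dots,y_N$
occurs in $S^k(y_J)$, its letters are the $y_c$ with $c\in J$, each taken once.

Suppose that $\omega$ occurs in the term indexed by $f$, and let
$(c_1,\dots,c_s)$ be an under-list. By the previous paragraph, this list is the
concatenation of the sets $f^{-1}(c_1),\dots,f^{-1}(c_s)$, each taken in some order.
Thus $f$ also restricts to a weakly increasing self-map of each under-list.
Consequently, the preimage of a block is either empty or a block.

Let $B_1,\dots,B_\nu$ be the maximal blocks, which partition $C$ by Lemma
\ref{lem:blocks}. The $\nu$ sets $f^{-1}(B_a)$ cover $C$, and each lies in a single
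maximal block. Each of the $\nu$ maximal blocks must therefore equal exactly one of
these sets. So taking preimages permutes the maximal blocks. This permutation
preserves each over-list and the order of the blocks within it, and hence it is the
identity.

\emph{Step 2: the contribution of a block.}
A map $f$ in \eqref{eq:states} that preserves each maximal block amounts to an
independent choice of a weakly increasing self-map of each $B_a$. As the $B_a$ are
intervals in the under-lists, the coefficient of $\omega$ is a product with one factor
for each $B_a$. Since $S(y_c)=-y_c$, a block $\{c\}$ gives the factor $(-1)^{k(c)}$.

Now let $\{c,d\}$ be a bigon, with $d=c+1$ and with weights $2p$ and $2q+1$ in some
order. Put $X=y_{\{c,d\}}$ and $[y_c,y_d]=y_cy_d-y_dy_c$. From
$\Delta X=X\otimes1+y_c\otimes y_d+1\otimes X$ we get $S(X)=-X+y_cy_d$, and then
$S^2(X)=X-[y_c,y_d]$. Since $S^2$ is a ring automorphism fixing $y_c$ and $y_d$, for all
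integers $p$ and $q$ we have
\[
S^{2p}(X)=X-p[y_c,y_d],\qquad S^{2q+1}(X)=-X+y_cy_d+q[y_c,y_d].
\]
The two constant self-maps of the bigon together contribute the sum of these,
$y_cy_d+(q-p)[y_c,y_d]$. The identity map contributes $-y_cy_d$ if the bigon is
parallel, and $-y_dy_c$ if it is antiparallel. The total is
\[
(q-p)[y_c,y_d]\qquad\text{or}\qquad(q-p+1)[y_c,y_d],
\]
respectively. The factor we need is the coefficient of $y_cy_d$ in the first case, and
of $y_dy_c$ in the second. In both cases, it is the defect \eqref{eq:defect}.

Up to sign, then, the coefficient of $\omega$ in $Z_{\widetilde D}(y)$ is the product of
the defects of the bigons of $\widetilde D$. By Lemma \ref{lem:blocks} and the
hypothesis, this product is non-zero.
\end{proof}

\subsection{Residual properties of $vP_n$ and $vB_n$}

\begin{proof}[Proof of Theorem \ref{thm:rtfn}]
By Proposition \ref{prop:unip}, it is enough to show that a word $w$ which acts trivially
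on $(H_N\otimes H_N)^{\otimes n}$ for every $N$ represents the identity. Starting from
$D(w)$, delete bigons of defect zero until none is left, and call the resulting diagram
$D$. By Proposition \ref{prop:action} and Lemma \ref{lem:cancel}, we have
$Z_D=Z_{D(w)}=Z_\emptyset$ for every $H_N$. By Proposition \ref{prop:detect}, the diagram
$D$ has no crossings. Theorem \ref{thm:cht} now shows that $w=1$ in $vP_n$.

Groups of unitriangular integer matrices are torsion-free and nilpotent. Hence $vP_n$ is
residually torsion-free nilpotent, and so is its subgroup $vP_n^+$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:residual}]
Torsion-free nilpotent groups are bi-orderable, and this property passes to countable
direct products and to subgroups. So $vP_n$ is bi-orderable. Reducing unitriangular
integer matrices modulo a large power of $p$ shows that $vP_n$ is residually a finite
$p$-group. Since $vP_n$ has finite index in $vB_n$, the latter is residually finite.

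A finite-type invariant of pure virtual braids is a function on $vP_n$ whose linear
extension vanishes on some power of the augmentation ideal of the group ring; see
\cite{Lee}. The matrix entries of a unitriangular representation are such functions, and
by Theorem \ref{thm:rtfn} they separate the elements of $vP_n$.
\end{proof}

\begin{remark}
For $n\ge2$, the group $vP_n$ contains a non-abelian free group, so no single one of the
finite-rank representations from Proposition \ref{prop:unip} is faithful. Our argument
does not decide whether the virtual braid groups are linear.
\end{remark}

\end{document}
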